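\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cp}[1]{\mathbb{C}\mathrm{P}^{#1}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sn}{\mathsf n}
\newcommand{\st}{\mathsf t}
\newcommand{\sr}{\mathsf r}

\begin{document}

\title{Knotting of surfaces in arbitrary four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every closed oriented smooth $4$-manifold, every two-dimensional homology class is represented by infinitely many connected oriented surfaces, of any prescribed large genus, which are topologically isotopic but pairwise smoothly non-equivalent. In particular, such surfaces exist in $S^4$ and in every degree in $\Cp2$. They are distinguished by the universal coverings of their complements.

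We also lower from $5$ to $4$ the degree bound in Finashin's theorem on knotted plane curves with non-diffeomorphic cyclic branched coverings.
\end{abstract}
\maketitle

\section{Introduction}

\begin{thm}\label{main}
Let $X$ be a closed connected oriented smooth $4$-manifold and let $\alpha\in H_2(X)$. For every sufficiently large $g$, the class $\alpha$ contains an infinite sequence of smooth closed connected oriented surfaces $F_i$ of genus $g$, related by topological isotopies of $X$ supported in a $4$-ball, such that no two of the pairs $(X,F_i)$ are diffeomorphic. Moreover, the universal coverings of the complements $X\sm F_i$ are pairwise non-diffeomorphic.
\end{thm}

\begin{thm}\label{plane}
For every $d\ge4$, a non-singular curve of degree $d$ in $\Cp2$ is topologically isotopic to infinitely many smooth surfaces whose $d$-fold cyclic branched coverings are pairwise distinguished by their Seiberg--Witten invariants.
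\end{thm}

Finashin \cite{F} proved Theorem \ref{plane} for $d\ge5$, apart from the topological isotopy, which is due to Kim and Ruberman \cite{KR}. He also knotted certain curves in other simply connected complex surfaces. Kim \cite{K} knotted the plane curves of all degrees $d\ge3$; see \cite{BS} for a recent refinement. Those surfaces are detected by relative invariants, and the surgeries of that kind used in \cite{FSS} do not change the branched covering. For the knot group $\Z/2$, real Seiberg--Witten theory gives further examples \cite{Mi,JT}.

These results, like those of \cite{FS1,HS}, require a special manifold or a special surface. Theorem \ref{main} puts no condition on $X$ or $\alpha$. In $\Cp2$ it covers all degrees, including $0$ and $1$, and all large genera. In $S^4$, infinite families of non-orientable surfaces go back to \cite{FKV}. A smoothly knotted $2$-sphere with infinite cyclic group has been announced in \cite{O}; we know that preprint only from citations and do not use it.

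\begin{rem}
The surfaces of Theorem \ref{main} have large genus and non-abelian fundamental group of the complement. Those of Theorem \ref{plane} have genus $\frac12(d-1)(d-2)$ and group $\Z/d$, as in \cite{F}. We make no claim about surfaces of minimal genus for $d\le3$.
\end{rem}

Embeddings between oriented $4$-manifolds are assumed to preserve orientation. Lefschetz fibrations have only positive critical points, unless they are called achiral.

\subsection{The idea of the construction}
Finashin's surgery takes place in a ball and lifts to Fintushel--Stern knot surgery in a branched covering. To detect it he needs a covering with non-zero Seiberg--Witten invariants. We use instead the universal covering of the complement. The adjunction inequality applies there as soon as neighborhoods of its compact $2$-dimensional subsets embed in manifolds with non-zero invariants. This condition is much easier to meet; for instance, $\R^4$ satisfies it.

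Every class in every $X$ contains a \emph{singular} surface satisfying the condition, made of fibers and a multisection of an achiral Lefschetz fibration. We cancel its singular points against those of auxiliary surfaces in $S^4$, one of which contains the ball for the surgery. This adds summands $S^1\times S^3$ to $X$. We remove them by surgery on loops which are standard in the ambient manifold but complicated in the complement of the surface.

The idea of detecting a local change through embeddings of compact parts of an infinite covering comes from the exotic aspherical manifolds of \cite{DH}. For genus functions of open manifolds see \cite{G}. The cancellation of singular points in pairs was suggested by the removal of nodes in \cite{IP}.

\subsection{A twisted annulus rim-surgery}
We use the annulus rim-surgery of \cite{F} with one twist in the sense of \cite{K}, a combination considered in \cite[\S3.2]{KR}. Put
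$$f_0=(xy-1)(xy-2).$$
The circle action $(e^{i\theta}x,e^{-i\theta}y)$ on $\C^2$ has the orbit map $(xy,|x|^2-|y|^2)$ onto $\C\times\R$, and the curve $f_0=0$ is the preimage of the two lines $\{1,2\}\times\R$. Let $D^3$ be the unit ball centered at $(\frac32,0)$ and $U\cong S^1\times D^3$ its preimage. Take a horizontal circle in $D^3$ around both lines, and turn one of its halves over. The resulting unknot $m$ projects to a figure eight around $1,2\in\C$. Let $T=S^1\times m\subset U$, let $\nu T=S^1\times\nu m$ be a tubular neighborhood, and let $s\subset\partial\nu T$ be an orbit.

Let $K$ be a knot with exterior $N_K$, meridian $m_K$ and longitude $\ell_K$. Replace $\nu T$ by $S^1\times N_K$, gluing the meridian of $T$ to $\ell_K$, the $0$-framed parallel of $m$ to $m_K$, and $s$ to $[S^1]+m_K$. This turns $U$ into the mapping torus of a diffeomorphism of the $3$-ball $(D^3\sm\Int\nu m)\cup N_K$ which is the identity on the boundary. By Cerf's theorem, the result is diffeomorphic to $U$ relative to the boundary.

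Fix a round ball $B_0\supset U$ centered at $0$. If a surface $F\subset X$ is given by $f_0=0$ in a chart identified with $B_0$, the surgery produces a surface $F_K\subset X$ of the same genus and class. The zero set of any polynomial close to $f_0$ has such a chart, close to the identity. The standard homology equivalence $N_K\to S^1\times D^2$ gives a \emph{collapse} $X\sm F_K\to X\sm F$, equal to the identity outside $\nu T$. After the surgery, $T$ denotes a parallel copy of the torus in $\partial\nu T$.

Our local model is the curve
$$f=f_0+\varepsilon(x^5+y^6)+\varepsilon'=0,$$
with $\varepsilon,\varepsilon'$ small and generic. After a weighted rescaling, $f$ becomes a small deformation of $\varepsilon(x^5+y^6)$. So the part $S$ of this curve in a suitable large ellipsoid $B\supset B_0$ is a Milnor fiber of $x^5+y^6$. In particular, $\partial S$ is a knot and $\pi_1(B\sm S)=\Z$.

\begin{prop}\label{local}
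\begin{enumerate}
\item[(a)] The collapse induces an isomorphism of fundamental groups.
\item[(b)] For $-1<\beta<0$, the function $f_0^\beta$ has a single-valued branch on $T$, and $\int_Tf_0^\beta\,dx\wedge dy\ne0$.
\item[(c)] In the universal coverings of $B\sm S$ and $B\sm S_K$ the torus $T$ lifts to tori, each of which has non-zero intersection number with some closed surface.
\item[(d)] A topological isotopy of $B$ fixed on $\partial B$ takes $S$ to $S_K$.
\end{enumerate}
\end{prop}

\subsection{Good pairs}
Call a compact polyhedron in a $4$-manifold \emph{thin} if it collapses to a polyhedron of dimension at most $2$. An example is the union of a $2$-polyhedron in general position with disjoint tubular neighborhoods of points, circles and closed surfaces. A regular neighborhood of a thin polyhedron does not separate the manifold.

Put $h(p)=5p^3-6p^2+1$; the origin of this number is explained in Section \ref{s-milnor}. An open oriented $4$-manifold is \emph{embeddable} if, for each thin polyhedron $A$ in it and all sufficiently large primes $p$, a neighborhood of $A$ embeds in a Lefschetz fibration over $D^2$ with closed connected fiber of genus $h(p)$. Finitely many such neighborhoods embed disjointly in a single fibration, since fibrations of the same genus can be glued together over boundary arcs of their bases.

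A \emph{singular surface} is a closed oriented surface which is smoothly embedded except at finitely many points. Each of these points is modeled on one of the following germs in $\C^2$ or on its mirror image, obtained by reversing the ambient orientation:
$$
\sn:\ zw=0,\qquad \st:\ z(w^2-z)=0,\qquad \sr:\ z(w^2-z^2)=0 .
$$
All branches have the complex orientation, except for one of the three branches of $\sr$. Complex conjugation shows that reversing all branches preserves the type of a germ. Reversing one branch of $\sn$ gives its mirror image. Let
$$\sing F\in\Z\sn\oplus\Z\st\oplus\Z\sr$$
be the sum of the types of the singular points, with mirror images counted negatively.

Let $F$ be a singular surface in a closed oriented $4$-manifold $Y$. The \emph{local group} at a point of $F$, smooth or singular, is the fundamental group of the complement of $F$ in a small ball around it. The pair $(Y,F)$ is \emph{good} if each component $E$ of $Y\sm F$ satisfies the following conditions.
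\begin{enumerate}
\item[(G1)] $\pi_1(E)$ has a finite classifying complex.
\item[(G2)] The universal covering of $E$ is embeddable.
\item[(G3)] The local groups inject into $\pi_1(E)$.
\end{enumerate}

Take two points of $F$ which are both smooth or are of mirror types. Remove small balls around them and identify the boundary spheres, reversing the orientations of the spheres and of the links. We call the resulting pair the \emph{sum} at these points. The points may lie in the same component of $Y$.

\begin{prop}\label{sum}
The sum of a good pair at two points is good.
\end{prop}

\begin{prop}\label{fibered}
\begin{enumerate}
\item[(a)] For any $X$ and $\alpha$ as in Theorem \ref{main} there is a good pair $(X,F)$ such that $[F]=\alpha$ and the coefficient of $\st$ in $\sing F$ is even.
\item[(b)] Each of the elements
$$\pm(3\sr+2\sn),\qquad\pm(5\sr+4\sn),\qquad\pm(2\st+2\sr-4\sn)$$
equals $\sing F$ for some good pair $(S^4,F)$.
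\end{enumerate}
\end{prop}

\begin{prop}\label{milnor}
There are two good pairs $(S^4,F)$ which contain $(B,S)$ and have only nodes as singular points, the number of nodes being even for one pair and odd for the other.
\end{prop}

\begin{prop}\label{loops}
Let $(X\#k(S^1\times S^3),F')$ be a good pair containing $(B,S)$, where $F'$ is smooth, connected and of class $\alpha\in H_2(X)$. Then there is a smooth connected surface $F\subset X$ of the same genus and class such that:
\begin{enumerate}
\item[(a)] $(X,F)$ contains $(B,S)$;
\item[(b)] $\pi_1(X\sm F)$ has a finite classifying complex, and the meridian of $F$ has infinite order in it;
\item[(c)] every thin polyhedron in the universal covering of $X\sm F$ has a neighborhood which embeds in some $Z\#R$, where $Z$ is a closed simply connected symplectic manifold with $b_2^+>1$ and $R$ is a homology $4$-sphere.
\end{enumerate}
\end{prop}

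\subsection{Proof of Theorem \ref{main}}\label{s-proof}
For a closed oriented $4$-manifold $Z$ with $H_1(Z)=0$ and $b_2^+>1$, we view $SW_Z$ as an element of the group ring of $H_2(Z)$. We use the following facts.
\begin{enumerate}
\item[(S1)] If $Z$ is symplectic, then $SW_Z\ne0$ and $Z$ has simple type \cite{T1}. A connected sum with a homology sphere does not change $SW_Z$ \cite{KMT}.
\item[(S2)] Knot surgery along a torus $T$ with $T\cdot T=0$ and $[T]\ne0$ preserves the homology and the intersection form, and multiplies $SW_Z$ by $\Delta_K(e^{2[T]})$, where $\Delta_K$ is the symmetrized Alexander polynomial. Any gluing which takes $\ell_K$ to the meridian of $T$ is allowed. This is the formula of \cite{FS2}; in the stated generality it follows from \cite[Theorem 1.1]{T2} and \cite{MT}.
\item[(S3)] If $Z$ has simple type, $\kappa$ is a basic class and $\Sigma$ is a connected embedded surface of positive genus, then $2g(\Sigma)-2\ge\Sigma\cdot\Sigma+|\kappa\cdot\Sigma|$ \cite{KM,OS}.
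\end{enumerate}
The surgery in (S2) preserves simple type, because $\kappa\cdot T=0$ by (S3).

\smallskip
\emph{The surfaces.}
The elements in Proposition \ref{fibered}(b) generate the subgroup $\langle\sr,2\sn,2\st\rangle$. Take the disjoint union of the pair from Proposition \ref{fibered}(a) with a pair from Proposition \ref{milnor}, chosen so that the total coefficient of $\sn$ is even. Adding pairs from Proposition \ref{fibered}(b), we reach $\sing=0$. The singular points now split into mirror pairs, and we take the sums at all of them.

Further sums at smooth points outside $B$ make the surface and the ambient manifold connected. After that, each additional sum raises the genus by one. By Proposition \ref{sum}, for every large $g$ we get a pair of genus $g$ satisfying the assumptions of Proposition \ref{loops}. Let $F\subset X$ be the surface given by that proposition. The surfaces $F_K$ are topologically isotopic to $F$ inside $B$, by Proposition \ref{local}(d).

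\smallskip
\emph{The invariant.}
Let $\wt E$ and $\wt E_K$ be the universal coverings of $X\sm F$ and $X\sm F_K$. Let $\gamma(K)$ be the least $N$ such that $H_2(\wt E_K)$ is generated by closed connected embedded surfaces $\Sigma$ of positive genus with
$$2g(\Sigma)-2+|\Sigma\cdot\Sigma|\le N.$$
This number depends only on the unoriented diffeomorphism type of $\wt E_K$.

It is finite. Indeed, $X\sm F_K$ has the homotopy type of a finite complex, and its group $\pi$ has a finite classifying complex by Propositions \ref{local}(a) and \ref{loops}(b). By Schanuel's lemma, the cellular $2$-cycles of $\wt E_K$ form a finitely generated $\Z[\pi]$-module. So $H_2(\wt E_K)$ is generated by the translates of finitely many surfaces.

\smallskip
\emph{The estimate.}
We show that $\gamma(K)\ge2\delta$, where $\delta$ is the top exponent of $\Delta_K$. The preimage of $B\sm S$ in $\wt E$ consists of universal coverings of $B\sm S$. By Proposition \ref{local}(a), $\wt E_K$ is obtained from $\wt E$ by knot surgery along all the lifts of $T$. By Proposition \ref{local}(c), any generating set of surfaces in $\wt E_K$ has a member $\Sigma$ with $\Sigma\cdot T_1\ne0$ for some lift $T_1$.

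Let $T_1,\dots,T_r$ be the lifts whose surgery regions meet $\Sigma$, and choose closed surfaces $D_j\subset\wt E$ with $D_j\cdot T_j\ne0$. The part of $\Sigma$ outside the surgery regions, the neighborhoods $\nu T_j$ and the surfaces $D_j$ form a thin polyhedron in $\wt E$. Embed a neighborhood of it in $Z\#R$. The tori $T_j$ are homologically non-trivial there, because of the $D_j$. Knot surgery along them gives a closed manifold $Z_K$ of simple type, which contains a neighborhood of $\Sigma$ and has
$$SW_{Z_K}=SW_Z\cdot\prod_{j=1}^r\Delta_K(e^{2[T_j]})\ne0 .$$
Newton polytopes add under multiplication. Hence the largest and the smallest values of $\kappa\cdot\Sigma$ over the basic classes of $Z_K$ differ by at least $4\delta|T_1\cdot\Sigma|\ge4\delta$. Some basic class thus has $|\kappa\cdot\Sigma|\ge2\delta$, and (S3) gives $2g(\Sigma)-2+|\Sigma\cdot\Sigma|\ge2\delta$.

The $(2,2\delta+1)$ torus knots therefore give infinitely many values of $\gamma$. \qed

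\section{The topology of the knotting}

\noindent{\bf Proof of Proposition \ref{local}.}
(a) In the orbit space of $B_0$, join $\partial\nu m$ to the origin by an arc whose interior misses $\nu m$ and the two lines. Its preimage is a disc, so $s$ is null-homotopic in $X\sm(F\cup\Int\nu T)$. In $\pi_1(X\sm F_K)$ we thus have $m_K=[S^1]^{-1}$, and so $m_K$ commutes with the image of $\pi_1(N_K)$. Since $m_K$ normally generates $\pi_1(N_K)$, this image is cyclic. In the Van Kampen presentation we may therefore replace $\pi_1(S^1\times N_K)$ by its abelianization $\pi_1(\nu T)$, which gives $\pi_1(X\sm F)$.

(b) The function $f_0$ is constant on the orbits, and the figure eight winds around $1$ and $2$ in opposite directions. So $\arg f_0$ is single-valued on $T$. With $q=xy$ we have $dx\wedge dy=x^{-1}dx\wedge dq$. Integrate along the orbits and shrink the figure eight to the segment $[1,2]$ traversed twice. The absolute value of the integral is then
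$$2\pi\,|1-e^{2\pi i\beta}|\int_1^2\big((q-1)(2-q)\big)^\beta\,dq\ne0 .$$

(c) The isomorphism $\pi_1(B\sm S)\to\Z$ is induced by $\arg f$, so $T$ lifts to all coverings of $B\sm S$. Let $\widehat B=\{u^2=f\}$ be the double branched covering of $B$, and $T'\subset\widehat B$ a lift of $T$. The form $dx\wedge dy/u$ is holomorphic on $\widehat B$. It has a non-zero period on $T'$ by (b), since $f$ is close to $f_0$. As $\partial S$ is a knot, $\partial\widehat B$ is a rational homology sphere. Hence $D\cdot T'\ne0$ for some closed surface $D\subset\widehat B$.

The meridian of $S$ generates $\pi_1(\widehat B\sm S)=\Z$, so $D\cdot S=0$, and after tubing $D$ misses $S$. Since $H_2(\Z)=0$, the class of $D$ in $\widehat B\sm S$ is spherical. It therefore comes from a class in the universal covering, which has non-zero intersection number with some lift of $T$. Covering transformations give the claim for all lifts.

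The universal coverings of $B\sm S$ and $B\sm S_K$ are trivial over the surgery regions. By the Mayer--Vietoris sequence, the collapse induces an isomorphism of their homology. Having degree one, it preserves intersection numbers. This gives the claim for $S_K$.

(d) Conway and Powell \cite[Theorem 1.3]{CP} consider two surfaces in $D^4$ of the same genus, bounding the same knot, whose exteriors have fundamental group $\Z$. They prove that the surfaces are topologically ambiently isotopic relative to the boundary if there is an isometry of the $\Z[t^{\pm1}]$-intersection forms of the exteriors which induces the identity on the Alexander module of the knot. The collapse induces such an isometry, by the previous paragraph and because it is the identity on the boundary of the exterior. \qed

\section{Sums of pairs and surgery on loops}

\begin{lem}\label{wall}
Let $E$ be an open connected oriented $4$-manifold. Let $H\subset E$ be a connected two-sided properly embedded hypersurface which has the homotopy type of a finite complex and is covered by $\R^3$. Assume that on both sides $\pi_1(H)$ injects into the group of the adjacent component of $E\sm H$. If these components satisfy {\rm(G1)} and {\rm(G2)}, then so does $E$, and their groups inject into $\pi_1(E)$.
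\end{lem}

\begin{proof}
The group $\pi_1(E)$ is an amalgam or an HNN extension along $\pi_1(H)$. This gives the injectivity and (G1). The lifts of $H$ are copies of $\R^3$, and they cut $\wt E$ into universal coverings of the components of $E\sm H$.

Let $A\subset\wt E$ be a compact $2$-polyhedron in general position. It meets finitely many lifts of $H$. In a bicollar $\R^3\times[-1,1]$ of each of them, $A$ is the product of a finite graph with $[-1,1]$. Choose a $3$-ball $b$ containing the graph, and enlarge $A$ by $b\times[-1,1]$. If we now delete the sets $b\times(-\frac12,\frac12)$, we are left with thin polyhedra in finitely many embeddable pieces. For large $p$, their regular neighborhoods embed disjointly in one Lefschetz fibration of genus $h(p)$, with connected complement. A regular neighborhood of the enlarged $A$ is obtained from them by attaching oriented $1$-handles. These handles can be embedded along disjoint arcs in the complement.
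\end{proof}

\noindent{\bf Proof of Proposition \ref{sum}.}
Removing the two closed balls does not change the diffeomorphism type of $Y\sm F$. Apply Lemma \ref{wall} to the complement $H$ of the link in the sphere along which we glue. It fibers over the circle with an open surface as fiber, so it is covered by $\R^3$. Its group injects on both sides by (G3). The new pair inherits (G3), because the old groups inject into the new ones. \qed

\begin{lem}\label{closing}
A Lefschetz fibration over $D^2$ with closed connected fiber of genus $h\ge2$ embeds in a closed simply connected symplectic manifold with $b_2^+>1$.
\end{lem}

\begin{proof}
The argument is standard, cf.\ \cite{AO}. Every mapping class of a closed surface is a product of right-handed Dehn twists, so we can add critical points to make the total monodromy trivial. Add also those of the chain relation $(t_1\cdots t_{2h})^{4h+2}=1$, and close up to a fibration over $S^2$. Its total space is symplectic \cite[Theorem 10.2.18]{GS}. It is simply connected, since the curves of the chain kill the group of the fiber. It contains the Milnor fiber of $x^2+y^{2h+1}+z^{4h+2}$, which has $b_2^+>1$.
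\end{proof}

\noindent{\bf Proof of Proposition \ref{loops}.}
Let $Y=X\#k(S^1\times S^3)$ and $\Gamma=\pi_1(Y\sm F')$. Let $\mu\in\Gamma$ be a meridian, and let $\tau_1,\dots,\tau_k\in\Gamma$ project to the generators of the summands $S^1\times S^3$. All these elements have infinite order. Add three more summands $S^1\times S^3$ away from $F'\cup B$, with generators $\xi,\eta,\zeta$, and call the result $Y'$.

Following the pattern of the Adian--Rabin construction, we put
$$
\begin{array}{lll}
u_1=\xi\mu\xi^{-1},& v_1=\zeta\eta\zeta^{-1},\\[2pt]
u_2=\xi^2\mu\xi^{-2},& v_2=\eta\zeta\eta,\\[2pt]
u_3=\mu\xi\mu,& v_3=\zeta^2\eta\zeta^{-2},\\[2pt]
u_{3+i}=\xi^{2+i}\tau_i\xi^{-2-i},\quad& v_{3+i}=\zeta^{2+i}\eta\zeta^{-2-i},\quad& i=1,\dots,k.
\end{array}
$$
The $u_j$ freely generate a subgroup of $\Gamma*\langle\xi\rangle$. Indeed, the normal form of a non-empty reduced word in the $u_j$ with $j\ne3$ begins and ends with non-zero powers of $\xi$, whereas that of a non-zero power of $u_3$ begins and ends with non-trivial elements of $\Gamma$. For the same reason the $v_j$ freely generate a subgroup of $\langle\eta\rangle*\langle\zeta\rangle$.

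Represent the elements $u_jv_j^{-1}$ by disjoint embedded loops $l_j\subset Y'\sm F'$. They can be chosen outside $B$, since $\pi_1(\partial B\sm S)$ maps onto $\pi_1(B\sm S)$. Perform surgery on $l_1,l_2,\dots$ in this order, with any framings. In the ambient manifold $\mu$ is trivial, so the successive loops are freely homotopic to $\eta^{-1},\zeta^{-1},\xi,\tau_1,\dots,\tau_k$ at the moments when they are used. Homotopic loops in a $4$-manifold are isotopic, and surgery on $S^1\times\mathrm{pt}\subset S^1\times S^3$ gives $S^4$ for either framing. Thus each surgery removes one summand $S^1\times S^3$ and preserves the identification of the second homology with $H_2(X)$. We obtain a surface $F\subset X$ of class $\alpha$ which satisfies (a).

The group of its complement is the amalgam
$$\pi=(\Gamma*\langle\xi\rangle)*_{u_j=v_j}(\langle\eta\rangle*\langle\zeta\rangle).$$
Hence $\Gamma$ injects into $\pi$. Let $\mathcal K$ be the finite complex obtained from $K(\Gamma,1)\vee S^1\vee S^1\vee S^1$ by attaching $2$-cells along the $u_jv_j^{-1}$. It is homotopy equivalent to the double mapping cylinder of the amalgam, so it is aspherical. This proves (b).

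In the universal covering of $\mathcal K$, shrink each component of the preimage of $K(\Gamma,1)$ to a point. We get a contractible $2$-complex; let $\mathcal G$ be its $1$-skeleton. The lifts of the loops $l_j$ form a basis of $H_1(\mathcal G)$. Hence
\begin{equation}\label{basis}
\text{the lifts of the $l_j$ form a basis of a direct summand of $C_1(\mathcal G)$.}
\end{equation}
Let $\widehat E$ be the covering of $Y'\sm F'$ with group $\pi$. It is a connected sum of copies of the universal covering of $Y\sm F'$, with one copy for each vertex of $\mathcal G$ and one neck $S^3\times I$ for each edge. The universal covering $\wt E$ of $X\sm F$ is obtained from $\widehat E$ by surgery on all lifts of the $l_j$.

Let $A\subset\wt E$ be a compact $2$-polyhedron in general position. It meets the surgery regions $D^2\times S^2$ of a finite set $\Lambda$ of lifted loops. Its part outside these regions, together with the tubular neighborhoods of the loops of $\Lambda$, is a thin polyhedron $A'\subset\widehat E$. Suppose that $A'$ meets $e$ necks. Replace its part in each of these necks by the two $4$-balls which were removed to attach the neck. This gives thin polyhedra in finitely many copies of an embeddable manifold. By Lemma \ref{closing}, their neighborhoods embed disjointly in a manifold $Z$ as in (c).

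Restoring the necks, we embed a neighborhood of $A'$ in $Z\#e(S^1\times S^3)$. The first homology of this manifold is the subgroup of $C_1(\mathcal G)$ spanned by the $e$ edges. By \eqref{basis}, we can complete $\Lambda$ to a basis of it by further loops, chosen disjoint from $A'$. Surgery on all $e$ loops gives a manifold containing a neighborhood of $A$. Since $Z$ is simply connected, the loops are isotopic into the summand $\#e(S^1\times S^3)$. So this manifold is $Z\#R$, where $H_1(R)=0$ and $\chi(R)=2$. Thus $R$ is a homology sphere, and (c) holds. \qed

\section{Surfaces made of fibers and multisections}\label{s-fibered}

All our singular surfaces are closed up in the same way. Let $Y^\circ$ be a compact connected oriented $4$-manifold with boundary $S^1\times S^2$. Let $F^\circ\subset Y^\circ$ be a singular surface bounded by $2n$ circles $S^1\times\mathrm{pt}$, with $n$ circles oriented in each direction. Move the $n$ positive points to the northern hemisphere, and the negative points to their images under the reflection $\rho$ in the equator. Put $Y=Y^\circ\cup S^1\times D^3$. Let $F$ be the union of $F^\circ$, the products of $S^1$ with the $n$ vertical chords joining the points, and the torus $S^1\times(\text{equator})$. We call $(Y,F)$ the \emph{closure} of $(Y^\circ,F^\circ)$.

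Put $W=Y^\circ\sm F^\circ$. Let $Q$ be the sphere with the $2n$ points removed, and $Q_\pm$ its open hemispheres. The complement of the equator in $D^3$ is foliated by vertical chords. So $Y\sm F$ is obtained from $W$ by deleting the torus and identifying $S^1\times Q_+$ with $S^1\times Q_-$ by $\mathrm{id}\times\rho$. In other words, $Y\sm F$ contains a non-separating hypersurface $H\cong S^1\times Q_+$ with complement $\Int W$. The meridian of the torus crosses $H$ once, and therefore has infinite order.

We use the closure in two situations.

\smallskip
(I) Let $C\subset\Cp1\times\Cp1$ be an algebraic curve in coordinates $(z,w)$, transverse to the line $z=\infty$. Call the lines $z=\mathrm{const}$ \emph{vertical} and the lines $w=\mathrm{const}$ \emph{horizontal}. Give each component of $C$ either its complex orientation (\emph{positive}) or the opposite one (\emph{negative}), so that the intersection number with a vertical line is zero. Near $z=\infty$ the pair is a product over a disc. Removing this product, we get $Y^\circ=\Delta\times\Cp1$, where $\Delta\subset\C$ is a large disc, and $F^\circ=C\cap Y^\circ$. Here $Y=S^4$.

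\smallskip
(II) Baykur \cite[\S5]{B}, building on \cite{EF}, proved that any closed oriented $X$ splits as $X_+\cup X_-$, where $X_+$ and $-X_-$ carry Lefschetz fibrations over $D^2$ with bounded fibers and homologically non-trivial vanishing cycles, inducing the same open book on the common boundary. After common positive stabilizations the page $P$ has connected boundary, and so the vanishing cycles are non-separating. Gluing the fibrations along the pages, as in \cite[\S4]{B}, gives
$$X=X^\circ\cup S^1\times D^3$$
and an achiral Lefschetz fibration $\phi\colon X^\circ\to S^2$ with fiber $P$. On $\partial X^\circ=S^1\times S^2$ it is the projection. We may assume that each fiber has at most one critical point. Here we take $Y^\circ=X^\circ$, so that $Y=X$. The following lemma is proved in the Appendix.

\begin{lem}\label{section}
Every $\alpha\in H_2(X)$ is represented by a closed surface $C\subset\Int X^\circ$, oriented by means of $\phi$, such that $\phi|_C$ is a double branched covering. The surface misses the critical points of $\phi$, and its branch points lie in regular fibers. Near each branch point there are coordinates, possibly reversing orientation, in which $\phi=z$ and $C=\{w^2=z\}$.
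\end{lem}

\noindent{\bf Proof of Proposition \ref{fibered}.}
We first describe the surfaces and then check that all the pairs are good.

(a) In situation (II), let $F^\circ$ consist of $C$, the singular fibers, the fibers through the branch points of $C$, and some further regular fibers. Orient the fibers through the branch points so that the tangencies have type $\pm\st$. Choose the further fibers so that there are $n\ge2$ fibers of each orientation. The number of branch points is even, and all the other singular points are nodes.

In the closure, two opposite fibers and the annulus joining them form a null-homologous cycle. Indeed, join their base points by an arc in $S^2$. The cycle bounds the preimage of this arc together with $S^1$ times a disc spanned by the arc and the chord. The torus is also null-homologous. So $[F]=[C]=\alpha$.

(b) We use situation (I). For $n=2,3$ take the diagonal $w=z$ and the lines $w=j$ and $z=j$, for $j=1,\dots,2n-1$. Make the diagonal and $n-1$ of the horizontal lines positive, and all the other lines negative. Each vertical line carries one point of type $\sr$ and $2n-2$ nodes. The nodes on $z=j$ contribute $n\sn-(n-2)\sn=2\sn$ if $w=j$ is positive, and $0$ otherwise. Hence
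$$\sing F=(2n-1)\sr+(2n-2)\sn .$$

Next take the positive curve $(z+1)w^2=z-1$ and the negative lines $w=2$ and $w=3$, each of which meets it once. Add the positive vertical lines through these two intersection points, and the positive vertical tangents $z=\pm1$. Each of the former contributes $\sr+\sn-\sn$, and each of the latter $\st-2\sn$. The total is $2\st+2\sr-4\sn$. The opposite elements are obtained by reversing the orientation of $S^4$.

In all these cases $\Int W$ is a locally trivial bundle whose base and fiber are non-compact surfaces of finite type. So it has the homotopy type of a finite complex and is covered by $\R^4$. It satisfies (G1) and (G2) for either orientation. Of the two factors of $S^1\times Q_\pm$, one lies in a fiber and the other projects to the base, and both maps are injective on $\pi_1$. So $\pi_1(H)$ injects on both sides, and Lemma \ref{wall} gives (G1) and (G2) for $Y\sm F$.

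It remains to check (G3). Near a singular point, the complement of $F$ is a subbundle over a small punctured disc, whose group injects into that of the base. The fiber of the subbundle is a disc with one or two punctures, or an annulus around a vanishing cycle. Its group injects into the group of the whole fiber, which is the twice punctured $P$ or a sphere with at least four punctures. So the local group injects into $\pi_1(W)\subset\pi_1(Y\sm F)$. Finally, every component of the smooth part of $F$, apart from the torus, is adjacent to a singular point. Hence all meridians have infinite order. \qed

\section{A good pair containing the Milnor fiber}\label{s-milnor}

\noindent{\bf Proof of Proposition \ref{milnor}.}
We use situation (I) of Section \ref{s-fibered} with $C=C_1\cup\dots\cup C_4$. Here $C_i$ is a generic smooth curve meeting the vertical lines in $a_i$ points and the horizontal lines in $b_i$ points, where
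$$(a_i)=(5,1,5,1),\qquad (b_i)=(6,b,6,1),\qquad b\in\{1,2\}.$$
Take $C_1$ close to the curve $f(w,z)=0$, and the other three curves close to unions of vertical and horizontal lines missing $B$. Then $(B,C\cap B)\cong(B,S)$. Make $C_1,C_2$ positive and $C_3,C_4$ negative. In forming the closure, let $\rho$ match the points of $C_1$ with those of $C_3$, and the point of $C_2$ with that of $C_4$. The number of nodes is $\sum b_i(12-a_i)=95+11b$, so both parities occur.

\smallskip
\emph{The group.}
We need the following case of Nori's theorem \cite[Proposition 3.27]{N}. Let $C$ be a nodal curve in a smooth projective surface $V$, whose components are smooth and have positive squares, and let $L$ be a curve transverse to $C$. Then the kernel of $\pi_1(V\sm(C\cup L))\to\pi_1(V\sm L)$ is abelian.

For $L=\{z=\infty\}$ the complement $V\sm L$ is simply connected. So $G=\pi_1(W)$ is abelian, and
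$$G=\Z\langle\mu_1,\dots,\mu_4\rangle/(5\mu_1+\mu_2+5\mu_3+\mu_4)\cong\Z^3,$$
where $\mu_i$ is the meridian of $C_i$ with its complex orientation. The circle $\partial\Delta\times\mathrm{pt}$ represents $\lambda=\sum b_i\mu_i$. Each of the triples $\lambda,\mu_1,\mu_2$ and $\lambda,\mu_3,\mu_4$ is linearly independent, since neither $(6,1)$ nor $(6,b)$ is proportional to $(5,1)$.

The two homomorphisms $\pi_1(H)\to G$ therefore have the same kernel, namely the kernel of $\pi_1(Q_+)\to\Z\mu_1\oplus\Z\mu_2$. So $\pi_1(S^4\sm F)$ is an HNN extension of $G$ along $\Z^3$, and (G1) holds. The group $G$ injects into it and any two of the $\mu_i$ are independent, which gives (G3).

\smallskip
\emph{The branched coverings.}
For a prime $p>5$, let $V_p\to\Delta\times\Cp1$ be the covering with group $G/pG$ branched along $C$. Any two of the $\mu_i$ remain independent modulo $p$, so $V_p$ is a smooth complex surface. The projection $V_p\to\Delta$ has reduced fibers and hence isolated critical points. A small perturbation near these points makes it a Lefschetz fibration. Its fiber $Q_p$ is connected, since $\pi_1(Q)$ maps onto $G$. By the Riemann--Hurwitz formula, $-\chi(Q_p)=10p^3-12p^2$, so the genus is $h(p)$.

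The reflection $\rho$ induces the automorphism $\mu_1\leftrightarrow-\mu_3$, $\mu_2\leftrightarrow-\mu_4$ of $G$. So it lifts to the $G$-covering $\wt Q$ of $Q$, and each lift descends to an orientation-reversing diffeomorphism of $Q_p$.

\smallskip
\emph{The embedding.}
The universal covering of $S^4\sm F$ is a tree of copies of $\wt W$, with the lifts of the torus deleted. They are glued along hypersurfaces $\R\times\wt Q_+$, where $\wt Q_+\subset\wt Q$ is a component of the preimage of $Q_+$. A compact set $A$ lies in the union of the copies belonging to a finite subtree. For the edges $e$ of this subtree choose short intervals $I_e\subset\R$ which project to pairwise disjoint arcs of $\partial\Delta$, also denoted by $I_e$. By an isotopy compressing the $\R$-direction near each hypersurface, we arrange that $A$ meets the hypersurface of $e$ inside $\Int I_e\times\wt Q_+$.

For large $p$, the part of $A$ in each copy of $\wt W$ projects injectively to $\wt W/pG\subset V_p$, because only finitely many of its translates meet it. Take one copy of $V_p$ for each vertex of the subtree. The gluing map of $I_e\times\wt Q_+$ is the product of the identity and a lift of $\rho|_{Q_+}$. This lift extends to a lift of $\rho$ to $\wt Q$, and so defines a diffeomorphism of $I_e\times Q_p$. Glue the corresponding two copies of $V_p$ along $I_e\times Q_p$ by it. Since the arcs $I_e$ are disjoint, a neighborhood of $A$ embeds in the resulting manifold.

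The gluing maps reverse the boundary orientations, so the complex orientations of the copies of $V_p$ fit together. The copies of $\Delta$ are glued along a tree and form a disc, over which the manifold fibers. Passing to an adjacent copy reverses the orientations of both the base and the fiber. The critical points remain positive, because complex conjugation preserves the orientation of $\C^2$ and reverses that of $\C$. So we have a Lefschetz fibration of genus $h(p)$, and (G2) holds. \qed

\section{Branched coverings of the plane}

\noindent{\bf Proof of Theorem \ref{plane}.}
Non-singular curves of the same degree are smoothly isotopic. So we may take for $F\subset\Cp2$ the curve defined by a generic polynomial $f_d$ of degree $d\ge4$ close to $f_0$. By Proposition \ref{local}(a), $\pi_1(\Cp2\sm F_K)=\Z/d$. Kim and Ruberman \cite[Theorems 1.2 and 1.3]{KR} proved that in a simply connected manifold an annulus rim-surgery, twisted or not, which preserves a finite cyclic knot group gives a topologically isotopic surface. Hence $F_K$ is topologically isotopic to $F$.

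The $d$-fold covering branched along $F$ is the smooth simply connected surface $Y\subset\Cp3$ with affine equation $u^d=f_d$. For $d\ge4$ the form $dx\wedge dy/u^{d-1}$ is holomorphic on all of $Y$; in particular, $b_2^+(Y)>1$. By Proposition \ref{local}(b) with $\beta=(1-d)/d$, the torus $T$ has $d$ disjoint lifts $T_j$, and this form has a non-zero period on each. So $[T_j]\ne0$.

The covering $Y_K$ branched along $F_K$ is obtained from $Y$ by knot surgery along the $T_j$. Let $K$ be the $(2,2\delta+1)$ torus knot. By (S1) and (S2), the convex hull of the basic classes of $Y_K$ is the Minkowski sum of the non-empty convex hull for $Y$ and the segments $[-2\delta[T_j],2\delta[T_j]]$. The number of lattice points in this polytope strictly increases with $\delta$. The manifolds $Y_K$ have the same non-zero signature, so any diffeomorphism between them would preserve orientation and hence this number. \qed

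\begin{rem}
The twist is what makes $d=4$ possible. In \cite{F} the group is preserved because the complement of the curve and the annulus membrane has abelian fundamental group. As noted there, this fails for quartics.
\end{rem}

\section{Appendix: Two-valued sections in a given homology class}

\noindent{\bf Proof of Lemma \ref{section}.}
Let $\sigma_1,\sigma_2$ be disjoint sections of $\phi$ parallel to $\mathrm{pt}\times S^2\subset\partial X^\circ$. They are null-homologous in $X$. Let $D_1,\dots,D_r\subset S^2$ be small open discs around the critical values, let $D_0$ be a small open disc around a regular value, and put $\Omega=S^2\sm\bigcup D_i$.

Represent $\alpha$ by a surface in $X^\circ$, and add copies of $\pm\sigma_1$ to make its intersection number with a fiber zero. The smooth part of every fiber is connected, so after tubing the surface misses the fibers over the centers of the $D_i$. Thus $\alpha$ comes from a class $\alpha'\in H_2(\phi^{-1}(\Omega))$.

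Join $\partial D_0$ to the other circles $\partial D_i$ by disjoint arcs $c_i$, which cut $\Omega$ into a disc $\Omega'$. Since $H_2(P)=0$, the Mayer--Vietoris sequence reads
$$0\to H_2(\phi^{-1}(\Omega))\xrightarrow{\ \partial\ }\bigoplus_{i=1}^rH_1(c_i\times P)\xrightarrow{\ j\ }H_1(\Omega'\times P),$$
where $\partial$ is given by intersection with the hypersurfaces $\phi^{-1}(c_i)$. Write $\partial\alpha'=(\gamma_1,\dots,\gamma_r)$.

Over the discs $D_i$ put $C=\sigma_1\cup\sigma_2$. Over the arc $c_i$ keep $\sigma_1$, and alter $\sigma_2$ so that it runs along a loop in $P$ of class $\gamma_i$ missing $\sigma_1$. Extend both sections to a neighborhood of the discs and arcs.

Trivialize the fibration over $\Omega'$ and fix a complex structure on $\Int P$. The two sections define a map $\partial\Omega'\to\Sym^2(\Int P)$ which misses the diagonal. Its class in $\pi_1(\Sym^2P)=H_1(P)$ is $j\partial\alpha'=0$. Extend it to a smooth map of $\Omega'$ transverse to the diagonal, and let $C$ over $\Omega'$ be the graph of this two-valued function.

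Near a point mapped to the diagonal, $C$ has an equation $(w-\chi(z))^2=\psi(z)$, where $\psi$ is a local diffeomorphism by transversality. Taking $\psi(z)$ and $w-\chi(z)$ as coordinates gives the required model. Finally, $C-\sigma_1-\sigma_2$ is a cycle in $\phi^{-1}(\Omega)$ whose image under $\partial$ is $(\gamma_1,\dots,\gamma_r)$. It therefore represents $\alpha'$, and $[C]=\alpha$ in $X$. \qed

\end{document}
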